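\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\def\ra{\rightarrow}
\def\dra{\dashrightarrow}
\def\bA{{\mathbb A}}
\def\bF{{\mathbb F}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\fm{{\mathfrak m}}
\def\CH{\mathrm{CH}}
\def\Spec{\mathrm{Spec}}

\title[Stable birational types of quartics]{A very general quartic is not stably birational to a variety of smaller dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every characteristic, a very general hypersurface of degree at least four and dimension $n\ge 5$ is not stably birational to any variety of dimension less than $n$. In particular, it is neither ruled nor retract rational.
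\end{abstract}

\maketitle

\section{Introduction}

This note concerns hypersurfaces $X\subset \bP^{n+1}$ of degree $d\ge 4$ over an algebraically closed field $k$ of arbitrary characteristic. We call $X$ \emph{very general} if the coefficients of its equation are algebraically independent over the prime field.

The specialization method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} disproved stable rationality for many Fano varieties. These include quartic double fourfolds \cite{HPT}, through which Nicaise and Ottem reached quartic fivefolds \cite{NO}. Following work of Totaro \cite{Totaro}, Schreieder \cite{Sch19}, and Ottem \cite{Ottem}, very general hypersurfaces of every dimension were shown to be stably irrational by Hotchkiss for $d\ge 5$ \cite{Hotchkiss}, and by B\"ohning, von Bothmer, Pirutka, and Zhang for $d=4$ \cite{BBPZ}. Both results exclude characteristic two, where Schreieder's bound is $d\ge \log_2 n+3$ \cite{Sch21}.

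These theorems separate the stable birational type of $X$ from that of a point. We separate it from the type of every variety of smaller dimension:

\begin{theo}
\label{theo:main}
Let $X\subset\bP^{n+1}$ be a very general hypersurface of degree $d\ge 4$ and dimension $n\ge 5$. Then $X$ is not stably birational to any variety of dimension less than $n$. More precisely:
\begin{itemize}
\item[$(*)$] for every variety $W$ with $\dim W<n$ and every dominant rational map $\varphi:W\times\bA^m\dra X$, all closed points of the generic fiber of $\varphi$ have even degree.
\end{itemize}
\end{theo}

A stable birational equivalence with $W$ gives a map $\varphi$ whose generic fiber has a rational point, so $(*)$ implies the first assertion. It also implies that $X$ is not retract rational, in characteristic two as well, and that every uniruling of $X$ has even degree. In particular, $X$ is not ruled. For comparison, Koll\'ar's theorem \cite{Kollar95}, as recently sharpened by Fiammengo \cite{Fiammengo}, gives non-ruledness over the complex numbers for $d\ge 2\lceil (n+2)/3\rceil$.

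We degenerate $X$ to an affine variety $\cX_0$ with two properties:
\begin{itemize}
\item[({\bf B})] Base: $\cX_0$ is fibered over an elliptic curve $E$;
\item[({\bf D})] Diagonal: if $Y$ is the generic fiber, then for no dense open $U\subset Y$ is the diagonal divisible by $2$ in the Chow group of $U\times U$.
\end{itemize}
The first property confines rational curves to the fibers. The second prevents a chain of such curves, defined over the function field, from leading the generic point to a non-generic one. No resolution of singularities and no unramified cohomology are needed.

The degeneration is explicit. Let $R$ be a discrete valuation ring with maximal ideal $\fm$ and fraction field $K$. Choose a nonzero $\pi\in\fm$, and $e\in R$ such that $64e^3+27$ is a unit. (One may take $e=1$ in residue characteristic three, and $e=0$ otherwise.) In the coordinates
$$
t,\ s,\ y,\ z,\ x,\ u_2,\ u_4,\ldots,u_{n-2}
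$$
on $\bA^{n+1}$, put
\begin{align*}
A&=s-t^2, & C&=y^2+y-ts-et, & D&=z^2-2tyz+sy^2,\\
B&=z-ty, & C'&=yz+z-s^2-es,
\end{align*}
and define the quartic
\begin{equation}
\label{eqn:quartic}
\begin{split}
\Phi={}&\frac{A^2}{\pi^{10}}+\frac{A}{\pi^5}-x^3-ex+\frac{CC'}{\pi^2}+\frac{Cu_2^2}{\pi}+\frac{u_2D}{\pi^4}\\
&+\frac{Bu_4^2}{\pi^2}+u_4u_5^2+\cdots+u_{n-3}u_{n-2}^2 .
\end{split}
\end{equation}
The second line is absent for $n=5$ and has one term for $n=6$.

\begin{theo}
\label{theo:explicit}
Let $n\ge5$, and let $\Psi$ be a polynomial of any degree with coefficients in $\fm$. If $X=\{\Phi+\Psi=0\}\subset\bA^{n+1}_K$ is geometrically integral, then $X_{\bar K}$ satisfies $(*)$.
\end{theo}

Since $\Psi$ can be chosen general, this gives smooth projective quartics over $\bQ$ and over $\bF_p(\pi)$ that satisfy $(*)$ geometrically, for all $n\ge5$ and all primes $p$.

Two observations lie behind \eqref{eqn:quartic}. First, property (D) passes from a hypersurface to a generically twisted double cover branched along it. This can be iterated, and all the twisting parameters can be absorbed into a single one, which a curve can supply. This is the subject of Section~\ref{sect:geometry}. Second, $A=B=C=0$ is an elliptic curve, lying on a cubic scroll inside a quadric cone. Along this flag, $A^2$, $D$, and $CC'$ play the role of the squares of its three equations. In Section~\ref{sect:special} we use this to compute the special fiber. The theorems are proved in Section~\ref{sect:proof}.

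Several ingredients have precedents. Weighted rescalings of products of quadrics vanishing on a Segre variety are the main device of \cite{BBPZ}. Fixed curves of positive genus obstruct stable linearizability of cyclic actions on surfaces \cite{BP}, and cubics over iterated Laurent series fields are studied in \cite{CT}. Property (D) is a statement about correspondences at the generic point, as in \cite{KMP}. Specialization of $R$-equivalence \cite{Kollar04} was applied to retract rationality in \cite{CTP}.

The argument does not reach quartic fourfolds, quartic double spaces, or cubics. It also does not exclude a decomposition of the diagonal of $X$, so that conclusion of \cite{Hotchkiss,BBPZ} is not recovered here.

\section{Geometry of twisted double covers}
\label{sect:geometry}

Let $Y$ be a geometrically integral variety of dimension $m\ge1$ over a field $L$. Put
$$
\mathsf A(Y)=\varinjlim_{U}\ \CH_m(U\times_L U)/2,
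$$
where $U$ runs over the dense open subsets of $Y$. We say that $Y$ \emph{satisfies} (D) if the class $\delta_Y\in\mathsf A(Y)$ of the diagonal is nonzero. By flat pullback, if $Y_{L'}$ satisfies (D) for some field extension $L'/L$, then so does $Y$.

We will use this property in the following form.

\begin{lemm}
\label{lemm:generic}
Assume that $Y$ satisfies {\rm (D)}, and let $\bar Y$ be a projective closure. Let $f'$ be an extension of odd degree of $f=L(Y)$, and let $\eta\in Y(f')$ be the tautological point. If $P\in \bar Y(f')$ is rationally equivalent to $\eta$ on $\bar Y_{f'}$, then the image of $P:\Spec(f')\ra\bar Y$ is the generic point.
\end{lemm}

\begin{proof}
Otherwise some dense open $U\subset Y$ misses this image. Push the rational equivalence forward to $\bar Y_f$ and restrict it to $U_f$. We find that $[f':f]$ times the tautological point vanishes in
$$
\CH_0(U_f)=\varinjlim_{U'}\CH_m(U'\times U).
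$$
This point is the class of the diagonal and $[f':f]$ is odd, so $\delta_Y=0$.
\end{proof}

The key step is valid in every characteristic, although the cover is inseparable in characteristic two.

\begin{prop}
\label{prop:step}
Let $g\in L[x_0,\ldots,x_m]$ be absolutely irreducible, with $m\ge1$, and assume that $Y=\{g=0\}\subset\bA^{m+1}$ satisfies {\rm (D)}. Let $p\in L[x_0,\ldots,x_m]$ be a polynomial not divisible by $g$. Then
$$
Y'=\{g+b\,p\,w^2=0\}\subset\bA^{m+2}_{L((b))}
$$
is geometrically integral and satisfies {\rm (D)} over $L((b))$.
\end{prop}

\begin{proof}
The first assertion is Eisenstein's criterion at $g$. Suppose that the diagonal is divisible by $2$ in $\CH_{m+1}(V\times V)$ for some dense open $V\subset Y'$. We specialize twice.

\emph{First specialization.} The image of $Y'\setminus V$ in $\bA^{m+1}$ lies in a hypersurface $\{P=0\}$. We may assume that $P$ has coefficients in $L[[b]]$, is not divisible by $b$, and is divisible by $gp$. Put
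$$
U=\{P\ne0\}\subset\bA^{m+1}_{L[[b]]},\qquad h=g/p,
$$
and let $U_0\neq\emptyset$ be the special fiber of $U$. The function $h$ is a unit on $U$. After shrinking, $V$ is the cover $bw^2=-h(x)$ of the generic fiber of $U$.

Write $(x,w;x',w')$ for a point of $V\times V$, and set $\zeta=w/w'$ and $\sigma=1/w'$. This identifies $V\times V$ with the open subset $\{\sigma\ne0\}$ of
$$
\cW=\{\zeta^2h(x')=h(x),\ \ b=-\sigma^2h(x')\}\subset U\times_{L[[b]]}U\times\bG_m\times\bA^1.
$$
The complementary principal divisor $\{\sigma=0\}$ is
$$
W_0=\{\zeta^2h(x')=h(x)\}\subset U_0\times_L U_0\times\bG_m .
$$
Intersection with a principal divisor annihilates the cycles supported on it. So taking closures and intersecting with $\{\sigma=0\}$ defines a homomorphism
$$
\CH_{m+1}(V\times V)\ra\CH_{m+1}(W_0);
$$
see \cite[\S 2.6 and \S 20.1]{Fulton}. The closure of the diagonal is given by $x=x'$, $\zeta=1$, $b=-\sigma^2h(x)$. It meets $\{\sigma=0\}$ in the reduced scheme
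$$
\Delta^+=\{x=x',\ \zeta=1\}\simeq U_0.
$$
Hence $[\Delta^+]$ is divisible by $2$ in $\CH_{m+1}(W_0)$.

\emph{Second specialization.} Write the reduction of $P$ modulo $b$ as $g^rP_1$ with $g\nmid P_1$; then $p\mid P_1$. Put $U_1=\{P_1\ne0\}\subset\bA^{m+1}_L$ and $Y_1=Y\cap U_1$. The function $h$ is regular on $U_1$, its divisor is $Y_1$, and $U_0=U_1\setminus Y_1$. With $\zeta=\zeta_0/\zeta_1$, the scheme $W_0$ is open in
$$
W_1=\{\zeta_0^2h(x')=\zeta_1^2h(x)\}\subset U_1\times U_1\times\bP^1 .
$$
On $W_1$, the expressions
$$
\tau=h(x)/\zeta_0^2=h(x')/\zeta_1^2
$$
define a regular section of $\cO_{\bP^1}(-2)$, with zero locus $Y_1\times Y_1\times\bP^1$. Intersecting with this pseudo-divisor \cite[\S\S 2.3--2.4]{Fulton} and pushing forward along $\bP^1$ gives
$$
\theta:\CH_{m+1}(W_1)\ra\CH_m(Y_1\times Y_1)\ra \mathsf A(Y).
$$

The complement of $W_0$ in $W_1$ is the union of three closed subsets, and $\theta$ kills the cycles supported on each of them:
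\begin{itemize}
\item $\{\tau=0\}$. On such cycles, the intersection is multiplication by $c_1(\cO_{\bP^1}(-2))$, which is divisible by $2$.
\item $\{\zeta_0=0\}=Y_1\times U_1$. Since $U_1$ is open in $\bA^{m+1}$, the group $\CH_{m+1}(Y_1\times U_1)$ is generated by the cycles $\{q\}\times U_1$, for closed points $q\in Y_1$ \cite[Propositions 1.8 and 1.9]{Fulton}. The image of such a cycle is supported on $\{q\}\times Y_1$. It vanishes in $\mathsf A(Y)$ because $m\ge1$.
\item $\{\zeta_1=0\}=U_1\times Y_1$. This case is symmetric to the previous one.
\end{itemize}
Therefore $\theta$ factors through $\CH_{m+1}(W_0)/2$, and $\theta(\Delta^+)=0$. On the other hand, the closure of $\Delta^+$ in $W_1$ is a copy of $U_1$, on which $\tau=h$. So $\theta(\Delta^+)=\delta_Y\ne0$, a contradiction.
\end{proof}

Each application of Proposition~\ref{prop:step} introduces a new parameter. For the following tower, one parameter suffices. Let $\kappa$ be a field and let $e\in\kappa$ satisfy $64e^3+27\ne0$, so that $v^2+v=x^3+ex$ is an elliptic curve. For $j\ge1$ put
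\begin{equation}
\label{eqn:tower}
g_j(t)=v^2+v-x^3-ex+tu_1^2+u_1u_2^2+\cdots+u_{j-1}u_j^2 .
\end{equation}

\begin{prop}
\label{prop:tower}
The hypersurface $\{g_j(t)=0\}\subset\bA^{j+2}_{\kappa((t))}$ is geometrically integral and satisfies {\rm (D)}.
\end{prop}

\begin{proof}
An elliptic curve $E$ satisfies (D). Indeed, a divisor class on $E\times E$ induces an endomorphism of $E$. Components of fibers of the two projections induce zero, and the diagonal induces the identity, which is not twice an endomorphism. Proposition~\ref{prop:step}, with $p=1$, now gives the case $j=1$.

Assume the statement for $j$. Apply Proposition~\ref{prop:step} over $L=\kappa((a))$, with $g=g_j(a)$ and $p=u_j$. It shows that
\begin{equation}
\label{eqn:two}
g_j(a)+b\,u_ju_{j+1}^2=0
\end{equation}
is geometrically integral and satisfies (D) over $L((b))$. Replace $u_i$ by $b^{c_i}u_i$, where
$$
c_i=(-1)^{i-1}2^{j-i}\quad (1\le i\le j),\qquad c_{j+1}=-(1+c_j)/2.
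$$
These are integers, with $c_i+2c_{i+1}=0$ for $i<j$ and $1+c_j+2c_{j+1}=0$. Thus \eqref{eqn:two} becomes $g_{j+1}(ab^{2^j})=0$. This is the base change of $\{g_{j+1}(t)=0\}$ along the field embedding
$$
\kappa((t))\hookrightarrow L((b)),\qquad t\mapsto ab^{2^j},
$$
and both properties descend to $\kappa((t))$.
\end{proof}

\section{The special fiber}
\label{sect:special}

Let $X$ be as in Theorem~\ref{theo:explicit}, and put $\kappa=R/\fm$.

\subsection{Computation in a chart}
\label{subsect:chart}
Expanding both sides gives the identities
\begin{equation}
\label{eqn:identities}
D=B^2+y^2A,\qquad C'=tC+(y+1)B-(s+e)A.
\end{equation}
We introduce new coordinates
$$
v=A/\pi^5,\qquad u_3=B/\pi^2,\qquad u_1=C/\pi,
$$
and eliminate $s=t^2+\pi^5v$ and $z=ty+\pi^2u_3$. This identifies $\bA^{n+1}_K$ with the hypersurface
\begin{equation}
\label{eqn:first}
y^2+y-t^3-et=\pi u_1+\pi^5tv
\end{equation}
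in the space $\bA^{n+2}_K$ with coordinates $t,y,x,v,u_1,\ldots,u_{n-2}$. By \eqref{eqn:identities},
\begin{align*}
CC'/\pi^2&=tu_1^2+\pi(y+1)u_1u_3-\pi^4(s+e)u_1v,\\
u_2D/\pi^4&=u_2u_3^2+\pi y^2u_2v.
\end{align*}
The remaining terms of \eqref{eqn:quartic} become exactly the remaining terms of $g_{n-2}(t)$. In the new coordinates $\Psi$ still has coefficients in $\fm$. So the equation $\Phi+\Psi=0$ takes the form
\begin{equation}
\label{eqn:second}
g_{n-2}(t)+\Psi'=0,
\end{equation}
where $\Psi'$ has coefficients in $\fm$.

Let $\cX\subset\bA^{n+2}_R$ be defined by \eqref{eqn:first} and \eqref{eqn:second}. Its generic fiber is $X$, and its special fiber is
$$
\cX_0=\{g_{n-2}(t)=0\}\subset E\times\bA^n,\qquad E:\ y^2+y=t^3+et .
$$

Put $L=\kappa(E)$, and let $Y\subset\bA^n_L$ be the generic fiber of $\cX_0\ra E$. The function $t$ is a local parameter at the rational point $(0,0)\in E$, so $L$ embeds in $\kappa((t))$. By Proposition~\ref{prop:tower}, $Y$ is geometrically integral and satisfies (D).

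All fibers of $\cX_0\ra E$ have dimension $n-1$, so every component of the hypersurface $\cX_0$ dominates $E$. Hence $\cX_0$ is integral of dimension $n$. Let $\xi$ be its generic point and $f=L(Y)$ its function field. The Jacobian determinant of \eqref{eqn:first} and \eqref{eqn:second} with respect to $(y,v)$ reduces to $(2y+1)(2v+1)$, which is nonzero in $f$. So $\cX$ is smooth over $R$ at $\xi$. Consequently $\cO_{\cX,\xi}$ is a discrete valuation ring, with fraction field $K(X)$ and residue field $f$.

\subsection{Rational curves through the generic point}
Let $\bar\cX\subset\bP^{n+2}_R$ be the closure of $\cX$, and $\bar\cX_0$ its special fiber. The latter may have further components at infinity; they will play no role. Recall that two $f'$-points of a projective scheme are \emph{$R$-equivalent} if they are joined by a chain of morphisms from $\bP^1_{f'}$, linked at images of $f'$-points.

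\begin{prop}
\label{prop:trap}
Let $f'/f$ be an extension of odd degree, and let $\eta\in\cX_0(f')$ be the tautological point. Every $P\in\bar\cX_0(f')$ that is $R$-equivalent to $\eta$ has image $\xi$.
\end{prop}

\begin{proof}
Let $\epsilon\in E(f')$ be the image of $\eta$, and let $\bar Y\subset\bP^n_L$ be the closure of $Y$. The fiber of $\cX_0$ over $\epsilon$ is $Y_{f'}$, and its closure in $\bP^{n+2}_{f'}$ is $\bar Y_{f'}$.

Let $\eta=P_0,P_1,\ldots,P_r=P$ be the successive points of a chain. We show by induction that $P_i$ lies in $Y(f')$ and is rationally equivalent to $\eta$ on $\bar Y_{f'}$. Assume this for $P_i$, and let $c:\bP^1_{f'}\ra\bar\cX_0$ join $P_i$ to $P_{i+1}$. Since $P_i$ lies in the affine chart, $c$ maps a dense open subset of $\bP^1_{f'}$ into $\cX_0$. The induced rational map to the genus one curve $E$ is constant, with value $\epsilon$. So $c$ factors through $\bar Y_{f'}$, where $P_{i+1}$ is therefore rationally equivalent to $\eta$. By Lemma~\ref{lemm:generic}, the image of $P_{i+1}$ is the generic point $\xi$ of $Y$. In particular, $P_{i+1}\in Y(f')$.
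\end{proof}

\section{Proof of the theorems}
\label{sect:proof}

We recall the specialization of $R$-equivalence; see \cite{Kollar04}.

\begin{lemm}
\label{lemm:special}
Let $\cO$ be a discrete valuation ring with fraction field $F'$ and residue field $f'$. Let $\cZ$ be a projective $\cO$-scheme and $c:\bP^1_{F'}\ra\cZ$ a morphism over $\cO$. Then the reductions of $c(0)$ and $c(1)$ are $R$-equivalent in $\cZ(f')$.
\end{lemm}

\begin{proof}
The map $c$ extends to a regular surface obtained from $\bP^1_{\cO}$ by successively blowing up closed points. On any such surface, the sections $0$ and $1$ meet the special fiber at $f'$-points that are joined by a chain of components isomorphic to $\bP^1_{f'}$, linked at $f'$-points. This follows by induction: blowing up an end point or a link inserts one more copy of $\bP^1_{f'}$, and any other blowup leaves the chain unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:explicit}]
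Suppose that $(*)$ fails for $\varphi:W\times\bA^m\dra X_{\bar K}$.

(1) \emph{A rational curve.} Over an extension of $\bar K(X)$ of odd degree, the domain of $\varphi$ has a point $(w,\alpha)$ that maps to the tautological point of $X$. Since $\bar K$ is infinite, there is an $\alpha_0\in\bar K^m$ such that $(w,\alpha_0)$ also lies in the domain. Put
$$
c(\lambda)=\varphi\bigl(w,(1-\lambda)\alpha+\lambda\alpha_0\bigr).
$$
Then $c(0)$ is the tautological point, while the coordinates of $c(1)$ generate a field of transcendence degree at most $\dim W<n$ over $\bar K$.

Replace $K$ by a finite extension, and $R$ by a discrete valuation ring of that extension dominating it. This preserves our hypotheses, since $\pi$ need not be a uniformizer. We may then assume that $c$ is defined over an extension $F'/K(X)$ of odd degree. It extends to a morphism $\bP^1_{F'}\ra\bar\cX$.

(2) \emph{A valuation.} There is a discrete valuation ring $\cO$ of $F'$, dominating $\cO_{\cX,\xi}$, whose residue field $f'$ has odd degree over $f$. For the separable part of $F'/K(X)$, this follows from the formula expressing the degree as $\sum e_if_i$. A nontrivial purely inseparable part occurs only in odd characteristic, and it contributes a purely inseparable residue extension, again of odd degree.

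(3) \emph{Specialization.} The reduction of $c(0)$ is $\eta\in\cX_0(f')$. By Lemma~\ref{lemm:special} and Proposition~\ref{prop:trap}, the reduction of $c(1)$ has image $\xi$. So the coordinates of $c(1)$ in $\bA^{n+2}$ lie in $\cO$, and $n$ of them have residues that are algebraically independent over $\kappa$. These $n$ coordinates are algebraically independent over $K$, contradicting (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $k_0\subset k$ be the prime field, and let $\Psi_1$ be an affine equation of $X$. Take $R=k[\pi]_{(\pi)}$, $K=k(\pi)$, and $e\in\{0,1\}$. The polynomial $\Phi$ has degree $4\le d$ and coefficients in $k_0(\pi)$.

Extend the coefficients of $\Psi_1$ to a transcendence basis of $k/k_0$. Send them to the corresponding coefficients of $\Phi+\pi\Psi_1$, and fix the other elements of the basis. The images are algebraically independent over $k_0(\pi)$, so this assignment extends to an embedding $k\hookrightarrow\bar K$. The base change of $X$ along it is the projective closure of $\{\Phi+\pi\Psi_1=0\}$. This is integral, and it satisfies $(*)$ by Theorem~\ref{theo:explicit}. A counterexample to $(*)$ over $k$ would remain one over $\bar K$, since $k$ is algebraically closed. Hence $X$ satisfies $(*)$.
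\end{proof}

The construction takes place near one point of the ambient space, so it applies more generally.

\begin{coro}
Let $V\subset\bP^N$ be a variety of dimension $n+1\ge6$, defined over an algebraically closed subfield $k_0\subset k$. Let $X$ be its section by a hypersurface of degree $d\ge4$ whose coefficients are algebraically independent over $k_0$. Then $X$ satisfies $(*)$.
\end{coro}

\begin{proof}
By Bertini's theorem, $X$ is integral. Choose affine coordinates on $\bP^N$ centered at a smooth $k_0$-point of $V$. We may assume that they consist of the $n+1$ variables of $\Phi$ and further variables $z_i$, and that near the origin $V$ is cut out by equations $z_i+h_i=0$, with $h_i$ vanishing to order at least two. After rescaling all coordinates by $\pi$, these become $z_i+\pi h_i'=0$, where $h_i'$ has coefficients in $R=k[\pi]_{(\pi)}$. As above, there is a $k_0$-embedding $k\hookrightarrow\bar K$ that carries the given hypersurface to $\{\Phi+\pi\Psi_1=0\}$, written in the rescaled coordinates.

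Adjoin the variables $z_i$ and the equations $z_i+\pi h_i'=0$ to the model $\cX$ of Section~\ref{subsect:chart}. Neither the special fiber nor the smoothness at $\xi$ is affected. In the original coordinates, the generic point of $\Spec(\cO_{\cX,\xi})$ specializes to the origin, so it lies on $V$. It has transcendence degree $n$ over $K$, and is therefore the generic point of the section. The proof of Theorem~\ref{theo:explicit} now applies without change.
\end{proof}

\end{document}
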